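\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[theorem]{Remark}
\newcommand{\C}{{\mathbb C}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\cO}{{\mathcal O}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\gr}{gr}
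\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\title{Coadjoint orbits and branching laws\\ via positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $H\rightarrow G$ be a homomorphism of connected complex linear algebraic groups.
According to the orbit method, restricting a representation from $G$ to $H$ should correspond to projecting a coadjoint orbit from $\g^*$ to $\h^*$.
For unipotent groups this is a theorem of Kirillov.
For reductive $G$ a form of it is known under a sphericity hypothesis.
Here we use reduction to positive characteristic to prove it, at the level of primitive ideals, for all $G$ and $H$.

We attach a coadjoint orbit $\Omega(X)$ to every simple $\g$-module $X$, and show that a non-zero $\h$-homomorphism between $X$ and a simple $\h$-module $Y$ forces $\Omega(Y)$ to lie in the projection of $\Omega(X)$.
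No closure is taken.
We prove a converse for primitive ideals when $H$ is unipotent, and when $H$ has a finite stabilizer on the relevant fibre.
Finally, we determine the associated variety of the intersection of a primitive ideal of a reductive Lie algebra with the enveloping algebra of any algebraic subalgebra.
\end{abstract}

\section{Introduction}

Let $G$ and $H$ be connected linear algebraic groups over $\C$, let $H\rightarrow G$ be a homomorphism, and let $\pr:\g^*\rightarrow\h^*$ be the induced map.
If $G$ is unipotent, the primitive ideals of $U(\g)$ correspond to coadjoint orbits, and restriction to a subgroup is governed by $\pr$ (\cite{kir}, \cite[Ch.~6]{dix}).
If $G$ is reductive, the associated variety of a primitive ideal $I$ is the closure of a single nilpotent orbit $\cO(I)$ \cite{bb,jos}.
One would like to know that Kirillov's rule still holds.

The model case is that of a symmetric subgroup $K$, with decomposition $\g={\mathfrak k}\oplus{\mathfrak p}$.
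The nilpotent $K$-orbits in ${\mathfrak p}\cong{\mathfrak k}^\perp$ were studied by Kostant and Rallis \cite{kr}, and in good positive characteristic by Levy \cite{levy}.
Each has half the dimension of the $G$-orbit containing it.
From this one deduces that the orbit attached to an irreducible Harish-Chandra module meets ${\mathfrak k}^\perp$ (Vogan \cite[Thm.~8.4]{vog2}).
Gourevitch and Sayag \cite{gs} extended the argument to modules with a functional invariant under a spherical subgroup, and to certain twisted models.
Related results concern Whittaker vectors \cite{kos,mat} and discretely decomposable restrictions \cite{kob}.

The proof in \cite{gs} is a dimension count.
It needs the boundary of $\cO(I)$ to meet $\h^\perp$ in small dimension, and for a general subgroup it gives only the inequality $2\dim(\overline{\cO(I)}\cap\h^\perp)\geq\dim\cO(I)$.
This paper removes the hypotheses on $H$, and also the assumption that $G$ is reductive.
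We pass to characteristic $p$, where an enveloping algebra is finite over a central copy of the functions on $\g^*$.
The main tasks are to show that annihilators survive reduction modulo $p$ (Sect.~\ref{sec:supp}), to identify the support of a primitive ideal (Sect.~\ref{sec:orbit}), and to produce invariant vectors in modular representations (Sect.~\ref{sec:linked}).

Throughout, $\sigma$ is either the identity of $\C$ or complex conjugation.
Each choice gives an orbit map, and our results hold for both.
If $T$ is a torus, then $\sigma$ acts on $\Lie(T)^*=X(T)\otimes\C$.
A character $\psi$ of $\g$ is a linear form on the Lie algebra of $G/G^{(1)}$, which is the product of a torus and a vector group.
Write $\psi=\psi_s+\psi_u$ accordingly, and set $\psi^\flat=\psi_s-\sigma\psi_s+\psi_u$.

\begin{theorem}\label{orbitintro}
There is a canonical map $I\mapsto\Omega(I)$ from primitive ideals of $U(\g)$ to coadjoint orbits of $G$, with the following properties.

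(a) $\dim\Omega(I)=\GK U(\g)/I$, and $I\subseteq I'$ implies $\Omega(I')\subseteq\overline{\Omega(I)}$.

(b) If $G$ is unipotent, then $\Omega(I)$ is the Kirillov orbit of $I$.

(c) Let $G$ be reductive.
If $\sigma=1$, then $\Omega(I)=\cO(I)$.
In general the semisimple part of $\Omega(I)$ is the orbit of $\lambda-\sigma\lambda$, where $\lambda$ is the infinitesimal character of $I$.

(d) If $I$ is the kernel of a character $\psi$, then $\Omega(I)=\{\psi^\flat\}$.
\end{theorem}

Let $I\subset U(\g)$ and $J\subset U(\h)$ be primitive.
We say that $I$ and $J$ are {\it linked} if the bimodule
$$U(\g)/(I+U(\g)J)$$
is faithful over $U(\g)/I\otimes(U(\h)/J)^{\rm op}$.
This is the ideal-theoretic form of the statement that $J$ occurs in the restriction of $I$.
For example, it holds whenever a simple $\h$-module with annihilator $J$ embeds in a simple $\g$-module with annihilator $I$.
Our main result is:

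\begin{theorem}\label{main}
(a) If $I$ and $J$ are linked, then $\Omega(J)\subseteq\pr\Omega(I)$.

(b) If $H$ is unipotent, then $I$ and $J$ are linked if and only if $\Omega(J)\subseteq\pr\Omega(I)$.

(c) If some point of $\Omega(I)\cap\pr^{-1}\Omega(J)$ has finite stabilizer in $H$, then $I$ and $J$ are linked.
\end{theorem}

The converse of (a) is false without some hypothesis (Rk.~\ref{sharp}).
For a simple module $X$, write $\Omega(X)=\Omega(\Ann X)$.

\begin{corollary}\label{modules}
Let $X$ be a simple $\g$-module and $Y$ a simple $\h$-module.
If $\Hom_\h(Y,X)\neq0$ or $\Hom_\h(X,Y)\neq0$, then $\Omega(Y)\subseteq\pr\Omega(X)$.
If there is a non-zero $\h$-invariant bilinear form on $X\times Y$, then $-\Omega(Y)\subseteq\pr\Omega(X)$.
\end{corollary}

This gives a necessary condition for a representation of a real reductive group to have a period over an arbitrary algebraic subgroup (Cor.~\ref{real}).
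For unipotent subgroups we obtain an exact criterion.

\begin{corollary}\label{whittaker}
Let $G$ be reductive, let $H$ be any unipotent subgroup, and let $\psi$ be any character of $\h$.
For a primitive ideal $I$, the following are equivalent:

(i) some simple module with annihilator $I$ contains a non-zero vector on which $\h$ acts by $\psi$,

(ii) $\psi\in\pr\cO(I)$.
\end{corollary}

For the subgroups which define finite $W$-algebras, the existence of such modules was studied by Premet \cite{prem1,prem2} and Losev \cite{losev}.
Finally, we describe the restriction of the ideal $I$ itself.

\begin{theorem}\label{intersect}
Let $I_\h$ be the inverse image in $U(\h)$ of a primitive ideal $I$ of $U(\g)$.
Then $\GK U(\h)/I_\h=\dim\pr\Omega(I)$.
If $G$ is reductive, the associated variety of $I_\h$ is $\overline{\pr\cO(I)}$.
\end{theorem}

Our results concern annihilators and complex orbits.
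They do not give multiplicities, and Thm.~\ref{main}(b),(c) do not assert the existence of homomorphisms between prescribed modules.

Several of the tools are borrowed.
Supports over the $p$-centre were used to study $D$-modules by Kontsevich \cite{kon} and Bitoun \cite{bit}.
Premet \cite{prem1,prem2} reduced primitive ideals of semisimple Lie algebras modulo suitable primes, and Sect.~\ref{sec:red} is close to his work; see also \cite[Prop.~7.3]{atw}.
The induction in Sect.~\ref{sec:orbit} follows the Mackey analysis of Dixmier, Duflo and Moeglin--Rentschler \cite{dix,duf2,mr}.
The family of algebras in Sect.~\ref{sec:deform} is that of Premet and Skryabin \cite{ps}.

{\it Notation.}
We write $U=U(\g)$.
The associated variety of a finitely generated $U$-module $M$ is ${\mathcal V}(M)\subseteq\g^*$, and that of an ideal $I$ is ${\mathcal V}(U/I)$.
The kernel of $\pr$ is $\h^\perp$.
The antipode is $u\mapsto u^t$.
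For ideals $I\subset U(\g)$ and $J\subset U(\h)$, we put $I\boxtimes J=I\otimes U(\h)+U(\g)\otimes J$.

\section{Preliminaries}\label{sec:prelim}

Since $G$ is connected, a left ideal of $U$ is two-sided if and only if it is $G$-stable.
We will use the following facts.

{\it (P1) For a prime ideal $I$ of $U$, the following are equivalent: $I$ is primitive; the ring of fractions of $U/I$ has centre $\C$; $I$ is not the intersection of the prime ideals strictly containing it (Dixmier, Moeglin \cite{moe}).}

{\it (P2) Every prime ideal of $U$ is an intersection of primitive ideals, and every endomorphism of a simple $U$-module is a scalar (\cite[3.1.15, 2.6.5]{dix}).}

{\it (P3) If $I$ is prime and $I\subsetneq I'$, then $\GK U/I'<\GK U/I$ (\cite[3.15]{kl}).}

{\it (P4) A non-zero nilpotent Lie algebra whose abelian characteristic ideals have dimension at most $1$ is a Heisenberg algebra, possibly of dimension $1$ (\cite[4.6.2]{dix}).}

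By (P1) and (P2), if $I$ and $J$ are primitive then so are $I^t$ and $I\boxtimes J$.
For reductive $G$, fix a Borel subgroup and a maximal torus in it, and let $L(\lambda)$ be the simple module with highest weight $\lambda$.

{\it (P5) Let $G$ be reductive and $I$ primitive.
Then $I=\Ann L(\lambda)$ for some $\lambda$, and $U/I$ has finite length as a bimodule.
If $\alpha$ is a simple root and $\langle\lambda,\alpha^\vee\rangle\notin{\mathbb Z}$, then $\Ann L(\lambda)=\Ann L(s_\alpha\cdot\lambda)$ (\cite{duf1}, \cite[Kap.~5--7]{jan}).}

If $\h\subseteq\g$ and $J$ is an ideal of $U(\h)$, let $\Ind J=\Ann(U/UJ)$, the largest two-sided ideal contained in $UJ$.
Then $\Ann(U\otimes_{U(\h)}Y)=\Ind(\Ann Y)$ for any $\h$-module $Y$ (\cite[5.1.7]{dix}).
Clearly $(\Ind J)^n\subseteq\Ind(J^n)$.
Since $U$ is free over $U(\h)$, $\Ind$ commutes with intersections.

We now describe the passage to characteristic $p$.
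The letter $R$ will denote a $\sigma$-stable finitely generated subring of $\C$.
A {\it reduction} of $R$ is a homomorphism $\phi:R\rightarrow k=\overline{\mathbb F}_p$, for some prime $p$, such that
$$\phi(\sigma r)=\phi(r)^p\qquad(r\in R).$$

\begin{lemma}\label{cheb}
Every $R$ has a reduction.
\end{lemma}

\begin{proof}
After inverting an element, we may assume that $R^\sigma$ is normal and that $R$ is a finite \'etale Galois extension of it, of degree $1$ or $2$.
By Chebotarev's theorem for schemes of finite type over ${\mathbb Z}$, the maximal ideals of $R^\sigma$ with Frobenius element $\sigma|_R$ have positive density.
Those whose residue field is not a prime field have density zero (see \cite[Ch.~9]{serre}).
\end{proof}

Any finite collection of groups, homomorphisms, points and finitely generated modules has a model over some $R$, and two models agree over a larger $R$.
We take the groups to be smooth and affine over $R$, with connected geometric fibres and free Lie algebras.
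The subscript $k$ denotes base change by $\phi$, and is omitted where no confusion can arise.
For an ideal $I$, we write $I_k$ for the kernel of $U_k\rightarrow(U/I)_k$.

A statement holds for {\it almost all} reductions if it holds for every reduction of some $R$.
By enlarging $R$, we may combine finitely many such statements and assume that $p$ is large.
In particular we may assume that $x^{[p]}=0$ on the Lie algebra of a given unipotent group.
Images, closures, intersections and dimensions of constructible sets commute with almost all reductions.
Hence, by Lemma~\ref{cheb}, an inclusion between constructible sets holds over $\C$ if and only if it holds for almost all reductions.
The same is true of non-emptiness.

Finally, we recall the generic freeness lemma.
It follows from \cite[2.6.3]{dix} on passing to an associated graded module.

{\it (P6) Let $\fs$ be a Lie algebra which is free of finite rank over $R$.
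Any finitely generated $U(\fs)$-module becomes free over $R$ after inverting one non-zero element of $R$.}

\section{Supports in positive characteristic}\label{sec:supp}

\subsection{The $p$-support}

For $x\in\g_k$ the element $\xi(x)=x^p-x^{[p]}$ is central in $U_k$.
Let $Z_0$ be the subalgebra generated by these elements.
Then $U_k$ is finite over $Z_0$, and $\xi(x)\mapsto x^p$ identifies $Z_0$ with the ring of $p$-th powers in $k[\g^*]$.
The identification is $G$-equivariant and compatible with homomorphisms of algebraic groups.
For $\chi\in\g_k^*$, let $U_\chi(\g)$ be the quotient of $U_k$ by the relations $\xi(x)=\chi(x)^p$.
Its modules are said to have {\it $p$-character} $\chi$.

For a finitely generated $U$-module $M$, put
$$\supp M_k=\{\chi\in\g_k^*\,|\,U_\chi(\g)\otimes_{U_k}M_k\neq0\}.$$
This is the zero set of the annihilator of $M_k$ in $Z_0$.
A point $\chi$ belongs to it if and only if $M_k$ has a non-zero homomorphism to a module with $p$-character $\chi$.
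For a two-sided ideal $I$, we write $S(I)=\supp(U/I)_k$.

The {\it asymptotic cone} of a closed subset of $\g_k^*$ is the zero set of the leading terms of the polynomials vanishing on it.

\begin{lemma}\label{basic}
Let $M$ be a finitely generated $U$-module.
For almost all reductions:

(a) The asymptotic cone of $\supp M_k$ is ${\mathcal V}(M)_k$, and $\dim\supp M_k=\GK M$.

(b) If $H\subseteq G$ and $M=U\otimes_{U(\h)}Y$ with $Y$ finitely generated, then $\supp M_k=\pr^{-1}(\supp Y_k)$.

(c) If $M$ is generated by a vector on which $\h$ acts by a character $\psi$, then $\supp M_k\subseteq\pr^{-1}(\psi^\flat)$.
\end{lemma}

\begin{proof}
(a) Choose a good filtration on $M_R$.
We may assume that $\gr M_R$ is free over $R$, so that $\gr M_k=(\gr M_R)_k$ has support ${\mathcal V}(M)_k$.
This module is finite over $\gr Z_0$, the ring of $p$-th powers in $k[\g^*]$.
So the filtration is also good for $Z_0$, and the support of $\gr M_k$ is the asymptotic cone of $\supp M_k$.
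A closed set has the same dimension as its asymptotic cone.

(b) This holds because $U_\chi(\g)$ is free over $U_{\pr\chi}(\h)$.

(c) For $x\in\h_k$, the central element $\xi(x)$ acts on $M_k$ by $\psi(x)^p-\psi(x^{[p]})$.
We compute this in the Lie algebra of $H/H^{(1)}$.
On the vector group it is $\psi_u(x)^p$.
If $x$ is the derivative of a cocharacter of the torus, then $x^{[p]}=x$.
Putting $r=\psi_s(x)\in R$, we have $\phi(r)=\phi(\sigma r)^p$, and hence $\phi(r)^p-\phi(r)=\phi(r-\sigma r)^p$.
\end{proof}

\subsection{Annihilators and base change}

An annihilator could a priori grow on reduction modulo $p$.
The following lemma prevents this, although the quotient which occurs in it need not be finitely generated.

\begin{lemma}\label{flat}
Let $\fa\rightarrow\fs$ be a homomorphism of Lie algebras which are free of finite rank over $R$, and let $M=U(\fs)v$ be a cyclic module.
After inverting a non-zero element of $R$, the quotient $M/U(\fa)v$ is flat over $R$.
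The annihilator of $v$ in $U(\fa)$ then commutes with every base change.
\end{lemma}

\begin{proof}
Let $U_n(\fs)$ be the standard filtration, and put $F_n=U(\fa)U_n(\fs)v$.
Then $\fa F_n\subseteq F_n$.
Since $[\fa,\fs]\subseteq\fs$, we also have $\fs F_n\subseteq F_{n+1}$.
The operators of degree one which $\fs$ induces on the associated graded module commute with each other.
Therefore $\bigoplus_{n\geq1}F_n/F_{n-1}$ is a module for the semidirect product of $\fa$ with an abelian copy of $\fs$.
It is generated by the image of $\fs v$, so by (P6) we may assume that it is free over $R$.
Each $F_n/F_{n-1}$ is then projective, and $M/F_0$ is flat.
It follows that $F_0=U(\fa)v$ still injects into $M$ after base change.
\end{proof}

\begin{proposition}\label{ann}
Let $M=Uv$ be a cyclic $U$-module.
For almost all reductions:

(a) The $\h$-module $Y=U(\h)v$ satisfies $\supp Y_k=\overline{\pr(\supp M_k)}$.

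(b) The ideal $(\Ann M)_k$ is $G$-stable, and $S(\Ann M)=\overline{G\cdot\supp M_k}$.
\end{proposition}

\begin{proof}
Let ${\mathcal L}\subset U_k$ be the annihilator of $v\in M_k$, and let $\fb={\mathcal L}\cap Z_0$.
Thus $\supp M_k$ is the zero set of $\fb$.

(a) By Lemma~\ref{flat}, $Y_k$ injects into $M_k$.
So the annihilator of $Y_k$ in the $p$-centre of $U(\h_k)$ is the inverse image of $\fb$.

(b) Regard $M'=R[G]\otimes_RM_R$ as a space of $M_R$-valued functions on $G$.
Let $x\in\g$ act on it by
$$(xf)(g)=(\Ad g)(x)f(g).$$
This action commutes with multiplication by $R[G]$.
A finite set of generators of $R[G]$ therefore makes $M'$ a module for $\fs=\g\oplus R^m$, with $R^m$ central.
The matrix $\Ad g$ is invertible over $R[G]$, so the pointwise action of an element of $\g$ is an $R[G]$-linear combination of the operators above.
Hence $M'$ is generated over $U(\fs)$ by the constant function $v$.

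Apply Lemma~\ref{flat} to $\g\subseteq\fs$.
Over $\C$ or over $k$, the annihilator of this function in the enveloping algebra of $\g$ consists of the $u$ such that $(\Ad g)(u)v=0$ for all $g$.
Over $\C$ this is the largest two-sided ideal which kills $v$, namely $\Ann M$.
We conclude that
$$(\Ann M)_k=\bigcap_{g\in G(k)}(\Ad g)({\mathcal L}),\qquad (\Ann M)_k\cap Z_0=\bigcap_{g\in G(k)}(\Ad g)(\fb).$$
A fixed power of $\sqrt{\fb}$ lies in $\fb$.
So the last ideal has the same zeros as $\bigcap_g(\Ad g)(\sqrt{\fb})$, and these form the set $\overline{G\cdot\supp M_k}$.
\end{proof}

\section{The orbit of a primitive ideal}\label{sec:orbit}

\subsection{Statement and first reductions}

Let $V\neq0$ be a finite-dimensional $\g_k$-module with $p$-character $\chi$.
We call $V$ {\it scalable} if there are an irreducible affine variety $C$, a non-constant invertible function $\tau$ on $C$, and an algebraic family $V_c$ $(c\in C)$ of module structures on the space $V$, such that:

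{\it - $V_c$ has $p$-character $\tau(c)\chi$ for all $c\in C$,}

{\it - $V_{c_0}=V$ for some $c_0$ with $\tau(c_0)=1$.}

\begin{theorem}\label{orbit}
Let $I$ be a primitive ideal of $U$.
There is a unique orbit $\Omega(I)\subseteq\g^*$ such that, for almost all reductions:

(a) $S(I)$ is the closure of $\Omega(I)_k$,

(b) every $\chi\in\Omega(I)_k$ is the $p$-character of a scalable module annihilated by $I_k$.
\end{theorem}

Uniqueness follows from (a).
Since $I_k$ is $G$-stable, it is enough to check (b) at one point of the orbit.
Existence will be proved by induction on $\dim G$, using the next lemma.

\begin{lemma}\label{steps}
(a) Let $N$ be a closed connected normal subgroup of $G$ with $\Lie(N)\subseteq I$.
If Thm.~\ref{orbit} holds for the image $I'$ of $I$ in $U(\Lie(G/N))$, then it holds for $I$, with $\Omega(I)=\Omega(I')$.

(b) Let $H\subseteq G$, and suppose that $I=\Ind J$, where $J$ is a primitive ideal for which Thm.~\ref{orbit} holds.
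If $\pr^{-1}\Omega(J)$ lies in a single $G$-orbit $\Omega$, then the theorem holds for $I$, with $\Omega(I)=\Omega$.
\end{lemma}

\begin{proof}
Part (a) is clear.
In (b), $I$ is the annihilator of $U/UJ$.
So Prop.~\ref{ann}(b) and Lemma~\ref{basic}(b) give $S(I)=\overline{G\cdot\pr^{-1}S(J)}=\overline{\Omega_k}$.

Let $\pr\chi\in\Omega(J)_k$, and let $V$ be a scalable $\h$-module with $p$-character $\pr\chi$ which is annihilated by $J_k$.
By the Poincar\'e--Birkhoff--Witt theorem, the modules $U_{\tau(c)\chi}(\g)\otimes_{U(\h)}V_c$ form an algebraic family.
Its member at $c_0$ is annihilated by $I_k$, since $I_k$ is two-sided and lies in $U_kJ_k$.
\end{proof}

\subsection{Reductive groups}\label{sec:red}

\begin{lemma}\label{reductive}
Thm.~\ref{orbit} and Thm.~\ref{orbitintro}(c) hold if $G$ is reductive.
\end{lemma}

\begin{proof}
Identify $\g^*$ with $\g$ by an invariant form.
Write $I=\Ann L(\lambda)$ and $s=\lambda-\sigma\lambda$.

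Suppose first that $s$ is central; this includes the case $\sigma=1$.
Let ${\mathcal N}$ be the nilpotent cone of $\g_k$.
Lemma~\ref{basic}(c), applied to the Borel subgroup, shows that $\supp L(\lambda)_k\subseteq s+{\mathcal N}$.
Hence by Prop.~\ref{ann}(b), $S(I)=s+Z$ for a closed $G$-stable subset $Z$ of ${\mathcal N}$.
Every $e\in{\mathcal N}$ has an associated cocharacter $\gamma$, and $\gamma(u)\cdot e=u^2e$ (see \cite[\S5]{levy}).
So $Z$ is a cone, and it is therefore the asymptotic cone of $S(I)$.
By Lemma~\ref{basic}(a), $Z$ is the closure of $\cO(I)_k$.
This proves (a), with $\Omega(I)=s+\cO(I)$.

Let $V$ be any simple module with $p$-character $s+e$ annihilated by $I_k$.
Twisting $V$ by $\gamma(u)$ gives a family of modules $V^u$ with $p$-characters $s+u^2e$.
Consider the pairs $(u,\mu)$, where $u\in k^\times$ and $\mu$ is a character of $\g_k$ with $p$-character $(u^2-1)s$.
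The coordinates of $\mu$ in a toral basis of $\g_k/[\g_k,\g_k]$ satisfy Artin--Schreier equations, so these pairs form a finite \'etale cover of $k^\times$.
Let $C$ be its component through $(1,0)$.
Then the family $V^u\otimes\mu$, with $\tau=u^2$, shows that $V$ is scalable.

Now let $s$ be non-central, so that $s=2i\im\lambda$.
By (P5) we may assume that $\im\lambda$ is dominant.
The centralizer $L$ of $s$ is then the Levi subgroup of a standard parabolic subgroup $Q$.
Let $Y$ be the simple $\fl$-module with highest weight $\lambda$, regarded as a $\fq$-module.
A highest weight vector in $U\otimes_{U(\fq)}Y$ has a weight $w\cdot\lambda$ which differs from $\lambda$ by a sum of roots.
So $w$ fixes $\im\lambda$ and belongs to the Weyl group of $L$.
The vector therefore lies in $1\otimes Y$.
It follows that $U\otimes_{U(\fq)}Y=L(\lambda)$, and $I=\Ind J$ with $J=\Ann_{U(\fq)}Y$.

By the first case and Lemma~\ref{steps}(a), the theorem holds for $J$, and $\Omega(J)=s+\cO'$ for a nilpotent orbit $\cO'$ of $L$.
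For $e\in\cO'$, the operator $\ad(s+e)$ is invertible on the nilradical $\fq^\perp$.
So $s+e+\fq^\perp$ is a single orbit of the unipotent radical of $Q$.
Lemma~\ref{steps}(b) now applies, and $\Omega(I)=G\cdot(s+\cO')$.
\end{proof}

\subsection{Abelian ideals}

Let $N$ be the unipotent radical of $G$ and let $\fn=\Lie(N)$.
The following lemma belongs to the classical theory (see \cite[Ch.~5]{dix} and \cite{mr}).
We give a proof in the form that we need.

\begin{lemma}\label{mackey}
Let $I$ be primitive and let $\fa\subseteq\fn$ be an abelian ideal of $\g$.
There exist $\mu\in\fa^*$, with stabilizer $\g_\mu$, and a primitive ideal $J$ of $U(\g_\mu)$, such that $I=\Ind J$ and $x-\mu(x)\in J$ for all $x\in\fa$.
\end{lemma}

\begin{proof}
Let $A=U/I$ and let $D$ be the image of $U(\fa)$ in $A$.
Any $G$-stable ideal $\fb$ of $D$ satisfies $A\fb=\fb A$.
The minimal primes of $D$ are $G$-stable and some product of them is zero.
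Since $A$ is prime, $D$ is a domain.

The elements of $A$ killed on the right by a non-zero element of $D$ form a $G$-stable left ideal, hence a two-sided ideal.
It is finitely generated on the left, so one such element kills all of it.
As $A$ is prime, this ideal is zero.
The same argument applies on the other side.
Hence the fraction field of $D$ embeds in the ring of fractions of $A$.
Its $G$-invariant elements are central there, so they are constant by (P1).
By Rosenlicht's theorem, ${\rm Spec}\,D\subseteq\fa^*$ has a dense orbit $G\cdot\mu$.

Let $\fm_\mu\subset D$ be the ideal of $\mu$ and let $M=A/A\fm_\mu$.
By equivariance, the pull-back of the right $D$-module $A$ along the orbit map is $\C[G]\otimes M$.
Since $A$ is torsion-free, it injects into this pull-back, and so $\bigcap_gA\fm_{g\cdot\mu}=0$.
The annihilator of $M$ in $A$ is $G$-stable and lies in $A\fm_\mu$.
Therefore $\Ann M=I$.

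Let $Y$ be any $\g_\mu$-module on which $\fa$ acts by $\mu$.
We claim that every submodule $M'$ of $U\otimes_{U(\g_\mu)}Y$ is induced from $M'\cap Y$.
Choose a basis $x_1,\ldots,x_n$ of a complement to $\g_\mu$, and $a_i\in\fa$ with $\mu([a_i,x_j])=\delta_{ij}$.
The associated graded of the induced module is $\C[x_1,\ldots,x_n]\otimes Y$.
The operator $a_i-\mu(a_i)$ lowers the filtration and induces $\partial/\partial x_i$.
So $\gr M'$ is stable under all $x_i$ and $\partial/\partial x_i$, and equals $\C[x_1,\ldots,x_n]\otimes(M'\cap Y)$.
This proves the claim.

Now $M$ is a quotient of the module induced from $U(\g_\mu)\otimes_{U(\fa)}\mu$.
By the claim it is itself induced, so $I=\Ind J_0$ for an ideal $J_0$ containing all $x-\mu(x)$.
Let $J_i$ run over the primitive ideals containing $J_0$.
By (P2), a power of $\bigcap J_i$ lies in $J_0$.
Since $I$ is prime, it follows that $I=\bigcap\Ind J_i$.
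Each $\Ind J_i$ is primitive, again by the claim.
So by (P1), one of them equals $I$.
\end{proof}

\subsection{The Heisenberg case}

\begin{lemma}\label{heis}
Suppose that $\fn$ is a Heisenberg algebra whose centre $\C z$ is central in $\g$, and that $z-1\in I$.
Then Thm.~\ref{orbit} holds for $I$.
\end{lemma}

\begin{proof}
Write $G=L\ltimes N$ with $L$ reductive, and $\fn=E\oplus\C z$ with $E$ an $L$-stable symplectic space.
Let ${\mathcal W}=U(\fn)/(z-1)$ be the Weyl algebra.
Symmetrized quadratic elements give an ${\rm Sp}(E)$-equivariant Lie homomorphism $q:\mathfrak{sp}(E)\rightarrow{\mathcal W}$ such that $[q(x),v]=xv$ for $v\in E$.
For $x\in\fl$, put $x'=x-q(x)$.
These elements commute with ${\mathcal W}$ and give an isomorphism
$$U/(z-1)\cong U(\fl)\otimes{\mathcal W}.$$
Since ${\mathcal W}$ is central simple, the ideals of this algebra correspond to those of $U(\fl)$.
So $I$ corresponds to $I'\otimes{\mathcal W}$, and $I'$ is primitive by (P1).

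Now reduce modulo $p$.
The quotient of ${\mathcal W}_k$ by the elements $v^p$ $(v\in E)$ is a matrix algebra $\End(F)$.
For $x\in\mathfrak{sp}(E)$, the element $q(x)^p-q(x^{[p]})$ is central, so it acts on $F$ by a scalar.
This scalar is the $p$-th power of an ${\rm Sp}(E)$-invariant linear form in $x$, and is therefore zero.
For $x\in\fl$ we have $\xi(x)=\xi(x')+q(x)^p-q(x^{[p]})$.
Write $(\eta,0,1)$ for the form which equals $\eta$ on $\fl$, vanishes on $E$ and takes the value $1$ at $z$.
We have shown that
$$U_{(\eta,0,1)}(\g)/I_k\cong(U_\eta(\fl)/I'_k)\otimes\End(F).$$
Every point of $S(I)$ takes the value $1$ at $z$, so it is $N$-conjugate to a form vanishing on $E$.
Hence $S(I)=G\cdot(S(I'),0,1)$.
By Lemma~\ref{reductive} this proves (a), with $\Omega(I)=G\cdot(\Omega(I'),0,1)$.

Let $V$ be a scalable module for $I'_k$ with $p$-character $\eta$.
Then $V_c\otimes F$ has $p$-character $(\tau(c)\eta,0,1)$.
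Passing to a component of a double cover of $C$, we may assume that $\tau=u^2$ with $u(c_0)=1$.
Twist $V_c\otimes F$ by the automorphism of $\g$ which fixes $\fl$, multiplies $E$ by $u(c)$ and multiplies $z$ by $\tau(c)$.
The result has $p$-character $\tau(c)(\eta,0,1)$.
This proves (b).
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Thm.~\ref{orbit}]
We use induction on $\dim G$.
By Lemma~\ref{steps}(a) we may assume that $I\cap\fn=0$, and by Lemma~\ref{reductive} that $\fn\neq0$.
For each abelian ideal $\fa\subseteq\fn$ of $\g$, choose $\mu$ and $J$ as in Lemma~\ref{mackey}.

Suppose that $\g_\mu\neq\g$ for some $\fa$.
Let $H$ be the identity component of the stabilizer of $\mu$.
By induction the theorem holds for $J$.
By Lemma~\ref{basic}(c), every element of $\Omega(J)$ restricts to $\mu$ on $\fa$.
Let $\chi\in\pr^{-1}\Omega(J)$.
For $a\in\fa$ we have $(\ad a)^2=0$, so $\exp(a)\cdot\chi=\chi+\mu([\,\cdot\,,a])$.
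The forms $\mu([\,\cdot\,,a])$ fill out $\h^\perp$.
Thus $\exp\fa$ is transitive on the fibre of $\pr$ through $\chi$, and $\pr^{-1}\Omega(J)$ is a single $H$-orbit.
We conclude by Lemma~\ref{steps}(b).

Otherwise every such $\fa$ consists of scalars modulo $I$.
Since $I\cap\fn=0$, it is central in $\g$ and has dimension at most $1$.
By (P4), we are in the situation of Lemma~\ref{heis}.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{orbitintro}]
Part (a) follows from Thm.~\ref{orbit}(a) and Lemma~\ref{basic}(a).
Part (c) is in Lemma~\ref{reductive}, and (d) follows from Lemma~\ref{basic}(c).
For (b), let $\chi$ be a point of the Kirillov orbit of $I$.
Then $I$ is the annihilator of the module induced from the character $\chi$ of a polarization at $\chi$.
By Lemma~\ref{basic}(b),(c) and Prop.~\ref{ann}(b), we have $\chi\in\overline{\Omega(I)}$.
But the orbits of a unipotent group on $\g^*$ are closed.
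\end{proof}

The antipode sends $\xi(x)$ to $-\xi(x)$, and the support of an outer tensor product is the product of the supports.
Therefore
\begin{equation}\label{product}
\Omega(I^t)=-\Omega(I),\qquad\Omega(I\boxtimes J)=\Omega(I)\times\Omega(J).
\end{equation}

\section{Linked ideals}\label{sec:linked}

\subsection{Invariants in scalable modules}\label{sec:deform}

In this subsection everything is over $k$.
Let $u(\h)$ denote the restricted enveloping algebra of $\h$.

\begin{lemma}\label{invariants}
Let $\chi\in\h^\perp$, and suppose that $x\cdot\chi\neq0$ for every non-zero $x\in\h$.
Then every scalable $\g$-module $V$ with $p$-character $\chi$ satisfies $V^\h\neq0$.
\end{lemma}

\begin{proof}
Following \cite{ps}, let $A$ be the $k[t]$-algebra generated by the vector space $\g$, with relations
$$xy-yx=t[x,y],\qquad x^p-t^{p-1}x^{[p]}=\chi(x)^p.$$
It is finite over $k[t]$.
The adjoint action of $\h$ extends to a restricted action on $A$ by derivations.
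Let $B=A\,\#\,u(\h)$ be the smash product.
As $u(\h)$ is a finite-dimensional Hopf algebra, it contains an element $\Lambda\neq0$ with $\h\Lambda=0$.

We claim that $\Lambda$ acts non-trivially on every non-zero $B/tB$-module $M$.
The ring $A/tA$ is commutative and local.
Its maximal ideal $\fm$ is nilpotent and is generated by the elements $y-\chi(y)$, $y\in\g$.
Let $x_1,\ldots,x_n$ be a basis of $\h$.
By hypothesis there are $y_j\in\g$ with $\chi([x_i,y_j])=\delta_{ij}$.
Put $f_j=y_j-\chi(y_j)$, and choose $v\in M\setminus\fm M$.
For multi-indices with $|\alpha|\leq|\beta|$, the Leibniz rule gives
$$x^\alpha f^\beta v\equiv\delta_{\alpha\beta}\,\beta!\,v\pmod{\fm M}.$$
Write $\Lambda=\sum c_\alpha x^\alpha$ with all $\alpha_i<p$, and take $\beta$ of largest degree such that $c_\beta\neq0$.
Then $\Lambda f^\beta v\equiv c_\beta\,\beta!\,v\not\equiv0$.
This proves the claim.

It follows that the finite $k[t]$-module $B/B\Lambda B$ has zero fibre at $t=0$.
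So its fibre at $t=a^{-1}$ is zero for all but finitely many $a\in k^\times$.
Let $V'\neq0$ be a $\g$-module with $p$-character $a\chi$.
It becomes a $B$-module if $t$ acts as $a^{-1}$, each generator $y\in\g$ of $A$ acts as $a^{-1}y$, and $u(\h)$ acts by restriction.
The last action makes sense because $\chi\in\h^\perp$.
Hence, outside a finite set of values of $a$, we have $0\neq\Lambda V'\subseteq(V')^\h$.

Apply this to the family $V_c$.
Since $\tau$ is non-constant, $V_c^\h\neq0$ on a dense open subset of $C$.
But this is a closed condition on $c$, so it also holds at $c_0$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{lemma}\label{criterion}
Let $P$ be a primitive ideal of $U$ and let $M$ be a cyclic $U/P$-module.
Then $\Ann M=P$ if and only if $\supp M_k$ meets $\Omega(P)_k$ for almost all reductions.
\end{lemma}

\begin{proof}
If $\Ann M=P$, then $G\cdot\supp M_k$ is dense in the closure of $\Omega(P)_k$ by Prop.~\ref{ann}(b).
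So $\supp M_k$ meets the open orbit.
Conversely, if it does so then $S(\Ann M)\supseteq\Omega(P)_k$.
Hence $\GK U/\Ann M\geq\GK U/P$ by Lemma~\ref{basic}(a), and $\Ann M=P$ by (P3).
\end{proof}

\begin{proposition}\label{trivialcase}
Let $P$ be a primitive ideal of $U$ and let $M=U/(P+U\h)$.

(a) If $\Ann M=P$, then $\Omega(P)\cap\h^\perp\neq\emptyset$.

(b) Let $\chi\in\Omega(P)\cap\h^\perp$.
If $H$ is unipotent, or if $\chi$ has finite stabilizer in $H$, then $\Ann M=P$.
\end{proposition}

\begin{proof}
By Lemma~\ref{basic}(c), $\supp M_k\subseteq\h^\perp$.
So (a) follows from Lemma~\ref{criterion}.

For (b), enlarge $R$ so that $\chi$ is defined over it.
By Thm.~\ref{orbit}(b) there is a scalable module $V$ with $p$-character $\chi_k$, annihilated by $P_k$.
If $H$ is unipotent, then $x^p=x^{[p]}+\chi_k(x)^p=0$ on $V$ for all $x\in\h_k$, and $V^\h\neq0$ by Engel's theorem.
If the stabilizer is finite, then $x\mapsto x\cdot\chi$ is injective on $\h$.
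It remains injective for almost all reductions, and $V^\h\neq0$ by Lemma~\ref{invariants}.
In both cases there is a non-zero homomorphism $M_k\rightarrow V$.
Hence $\chi_k\in\supp M_k$, and Lemma~\ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{main}]
Apply Prop.~\ref{trivialcase} to the diagonal homomorphism $H\rightarrow G\times H$ and the primitive ideal $P=I\boxtimes J^t$.
The module $M$ is then
$$U/I\otimes_{U(\h)}U(\h)/J=U/(I+UJ).$$
Thus $\Ann M=P$ if and only if $I$ and $J$ are linked.
By (\ref{product}), the points of $\Omega(P)$ which vanish on the diagonal copy of $\h$ are the pairs $(\chi,-\pr\chi)$ with $\chi\in\Omega(I)\cap\pr^{-1}\Omega(J)$.
Such a pair has the same stabilizer in $H$ as $\chi$.
Since $\pr\Omega(I)$ is $H$-stable, such a pair exists if and only if $\Omega(J)\subseteq\pr\Omega(I)$.
\end{proof}

\begin{rk}\label{sharp}
If $H=G$, then $I$ is linked only to itself, although many primitive ideals may share an orbit.
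So the converse of Thm.~\ref{main}(a) fails in general.
It can fail even if one is free to choose the ideals.
Let $\g=\mathfrak{so}(9)$, $\h=\mathfrak{so}(4)\oplus\mathfrak{so}(5)$ and $\sigma=1$.
The minimal nilpotent orbit meets $\h^\perp$.
If an ideal with this orbit were linked to an ideal of finite codimension in $U(\h)$, there would be a Harish-Chandra module of Gelfand--Kirillov dimension $6$.
No such module exists, by \cite[Thm.~2.13]{vog1}.

Some loss of information in $\Omega$ is also unavoidable.
The finite-dimensional simple $\mathfrak{sl}(2)$-modules must have orbit $\{0\}$ by Thm.~\ref{orbitintro}(a).
The restriction rule then forces every integral character of the maximal torus to have orbit $\{0\}$.
\end{rk}

\section{Applications}

\begin{proof}[Proof of Cor.~\ref{modules}]
Let $I=\Ann X$ and $J=\Ann Y$.
Consider the three $(\g\oplus\h)$-modules
$$\Hom_\C(Y,X),\qquad\Hom_\C(X,Y),\qquad(X\otimes Y)^*.$$
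They contain $X\otimes Y^*$, $X^*\otimes Y$ and $X^*\otimes Y^*$ respectively.
So their annihilators are $I\boxtimes J^t$, $I^t\boxtimes J$ and $I^t\boxtimes J^t$.

In each of them, a non-zero element $T$ generates a submodule which is dense for the topology of pointwise convergence.
For the third module this holds because $X\otimes Y$ is simple.
For the first, choose $y_0$ with $Ty_0\neq0$, and let linearly independent $y_1,\ldots,y_n\in Y$ and arbitrary $x_1,\ldots,x_n\in X$ be given.
By (P2) and Jacobson's density theorem, there are $b_i\in U(\h)$ with $b_iy_j=\delta_{ij}y_0$.
Choose $a_i\in U$ with $a_iTy_0=x_i$.
Then $\sum a_iTb_i$ sends each $y_j$ to $x_j$.
The second module is treated in the same way.

The operators of $U(\g\oplus\h)$ are continuous, so the submodule generated by $T$ has the same annihilator as the whole module.
Take $T$ to be $\h$-invariant.
We see that $(I,J)$, $(I^t,J^t)$ or $(I^t,J)$ respectively is a linked pair.
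Now apply Thm.~\ref{main}(a) and (\ref{product}).
\end{proof}

\begin{proof}[Proof of Cor.~\ref{whittaker}]
Take $\sigma=1$, and note that $\psi^\flat=\psi$.
Then (i) implies (ii) by Cor.~\ref{modules}.

Suppose that (ii) holds, and let $J\subset U(\h)$ be the kernel of $\psi$.
By Thm.~\ref{main}(b), $M=U/(I+UJ)$ is faithful over $U/I$.
The ring $U/I$ is prime and has finite length as a bimodule.
So it has a smallest non-zero ideal $\fb$, and $\fb^2=\fb$.
The module $\fb M$ is non-zero and finitely generated.
Let $X$ be a simple quotient of it.
Then $\fb X=X$, so $\Ann X=I$.
Since $H$ is unipotent, each element of $M$ is killed by a power of $J$.
The same is then true in $X$, which therefore contains a non-zero vector killed by $J$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{intersect}]
Apply Prop.~\ref{ann}(a) to $M=U/I$.
It shows that $S(I_\h)$ is the closure of $\pr\Omega(I)_k$.
The dimension formula follows from Lemma~\ref{basic}(a).
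If $G$ is reductive, take $\sigma=1$.
Then $\overline{\pr\cO(I)}$ is a cone, so it equals ${\mathcal V}(U(\h)/I_\h)$ by the same lemma.
\end{proof}

Taking the diagonal subgroup of $G\times G$ in Thm.~\ref{intersect}, we obtain:

\begin{corollary}
Let $G$ be reductive and let $X,X'$ be simple $\g$-modules, with annihilators $I,I'$.
The associated variety of $\Ann(X\otimes X')$ is the closure of $\cO(I)+\cO(I')$.
\end{corollary}

Finally, let $G$ be reductive and defined over ${\mathbb R}$, and let $G_{\mathbb R}$ be a finite cover of an open subgroup of $G({\mathbb R})$.
Let $\pi$ be an irreducible Casselman--Wallach representation of $G_{\mathbb R}$.
Its Harish-Chandra module is dense in it, and is a finite direct sum of simple $\g$-modules with a common annihilator.
Denote the corresponding orbit by $\Omega(\pi)$.

\begin{corollary}\label{real}
(a) Let $H$ be any closed connected subgroup of $G$ and let $\psi$ be any character of $\h$.
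If $\pi$ has a non-zero continuous $(\h,\psi)$-equivariant functional, then $\psi^\flat\in\pr\Omega(\pi)$.

(b) If $\pi_1\times\cdots\times\pi_n$ has a non-zero continuous $G_{\mathbb R}$-invariant multilinear form, then $0\in\Omega(\pi_1)+\cdots+\Omega(\pi_n)$.
\end{corollary}

\begin{proof}
In (a), the functional is non-zero on one of the simple summands, so Cor.~\ref{modules} and Thm.~\ref{orbitintro}(d) apply.
For (b), argue in the same way with the diagonal subgroup of $G^n$, using (\ref{product}).
\end{proof}

For $\sigma=1$, $\psi=0$ and spherical $H$, part (a) is due to Gourevitch and Sayag \cite{gs}.
When $\sigma$ is complex conjugation it gives a second condition, which involves the imaginary part of the infinitesimal character of $\pi$.

\begin{thebibliography}{99}
\bibitem{atw} F. Ambrosio, L. Topley, M. Westaway, Quantization of nilpotent coadjoint $GL_N$-orbit closures in positive characteristics, arXiv:2604.21597.
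\bibitem{bit} T. Bitoun, On the $p$-supports of a holonomic ${\mathcal D}$-module, Invent. Math. 215 (2019).
\bibitem{bb} W. Borho, J.-L. Brylinski, Differential operators on homogeneous spaces I, Invent. Math. 69 (1982).
\bibitem{dix} J. Dixmier, {\it Enveloping Algebras}, Amer. Math. Soc., 1996.
\bibitem{duf1} M. Duflo, Sur la classification des id\'eaux primitifs dans l'alg\`ebre enveloppante d'une alg\`ebre de Lie semi-simple, Ann. of Math. 105 (1977).
\bibitem{duf2} M. Duflo, Th\'eorie de Mackey pour les groupes de Lie alg\'ebriques, Acta Math. 149 (1982).
\bibitem{gs} D. Gourevitch, E. Sayag, Annihilator varieties of distinguished modules of reductive Lie algebras, with an appendix by I. Karshon, arXiv:2001.11746.
\bibitem{jan} J. C. Jantzen, {\it Einh\"ullende Algebren halbeinfacher Lie-Algebren}, Springer, 1983.
\bibitem{jos} A. Joseph, On the associated variety of a primitive ideal, J. Algebra 93 (1985).
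\bibitem{kir} A. A. Kirillov, Unitary representations of nilpotent Lie groups, Russian Math. Surveys 17 (1962).
\bibitem{kob} T. Kobayashi, Discrete decomposability of the restriction of $A_{\fq}(\lambda)$ with respect to reductive subgroups III, Invent. Math. 131 (1998).
\bibitem{kon} M. Kontsevich, Holonomic ${\mathcal D}$-modules and positive characteristic, Japan. J. Math. 4 (2009).
\bibitem{kos} B. Kostant, On Whittaker vectors and representation theory, Invent. Math. 48 (1978).
\bibitem{kr} B. Kostant, S. Rallis, Orbits and representations associated with symmetric spaces, Amer. J. Math. 93 (1971).
\bibitem{kl} G. Krause, T. Lenagan, {\it Growth of Algebras and Gelfand--Kirillov Dimension}, Amer. Math. Soc., 2000.
\bibitem{levy} P. Levy, Involutions of reductive Lie algebras in positive characteristic, Adv. Math. 210 (2007).
\bibitem{losev} I. Losev, Quantized symplectic actions and $W$-algebras, J. Amer. Math. Soc. 23 (2010).
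\bibitem{mat} H. Matumoto, Whittaker vectors and associated varieties, Invent. Math. 89 (1987).
\bibitem{moe} C. Moeglin, Id\'eaux primitifs des alg\`ebres enveloppantes, J. Math. Pures Appl. 59 (1980).
\bibitem{mr} C. Moeglin, R. Rentschler, Sur la classification des id\'eaux primitifs des alg\`ebres enveloppantes, Bull. Soc. Math. France 112 (1984).
\bibitem{prem1} A. Premet, Primitive ideals, non-restricted representations and finite $W$-algebras, Mosc. Math. J. 7 (2007).
\bibitem{prem2} A. Premet, Commutative quotients of finite $W$-algebras, Adv. Math. 225 (2010).
\bibitem{ps} A. Premet, S. Skryabin, Representations of restricted Lie algebras and families of associative ${\mathcal L}$-algebras, J. Reine Angew. Math. 507 (1999).
\bibitem{serre} J.-P. Serre, {\it Lectures on $N_X(p)$}, CRC Press, 2012.
\bibitem{vog1} D. Vogan, Singular unitary representations, in: Lecture Notes in Math. 880, Springer, 1981.
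\bibitem{vog2} D. Vogan, Associated varieties and unipotent representations, in: {\it Harmonic Analysis on Reductive Groups}, Progr. Math. 101, Birkh\"auser, 1991.
\end{thebibliography}

\end{document}
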